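\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\V}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\db}{\overline\partial}
\newcommand{\ov}{\overline}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\st}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\medskip\noindent Proof. }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{Local-to-Global Division Theorems and the Arveson--Douglas Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{description}
\item[Abstract.] Let $\Phi$ be any homomorphism of holomorphic vector bundles defined near the closure of a strictly pseudoconvex domain. We give a necessary and sufficient condition for $\Phi h=f$ to be solvable in a weighted Bergman space. The same condition describes the restrictions of Bergman and Hardy spaces to analytic subspaces which may be singular, nonreduced and tangent to the boundary. As an application, we prove the Arveson--Douglas conjecture without homogeneity: the quotient of the Bergman or Hardy space of the ball by the closure of any nonzero polynomial ideal is $p$-essentially normal for every $p$ greater than the dimension of its zero set.
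\item[Mathematics Subject Classification (2020):] 32A36, 32C35, 32W05, 47A13.
\end{description}

\begin{center}\textbf{Introduction}\end{center}

Given a homomorphism $\Phi:E\to E'$ of holomorphic vector bundles, the division problem asks which sections $f$ can be written as $\Phi h$ with $h$ holomorphic and of prescribed growth. The model result is due to Skoda ([S72]). Let $\Omega\subseteq\C^n$ be pseudoconvex, $\psi$ plurisubharmonic, $g\in\cO(\Omega)^r$, $q=\min\{n,r-1\}$ and $\varepsilon>0$. Then a holomorphic function $f$ equals $\sum g_ih_i$ with
\[
\int_\Omega|h|^2|g|^{-2q(1+\varepsilon)}e^{-\psi}dV\le\frac{1+\varepsilon}{\varepsilon}\int_\Omega|f|^2|g|^{-2(q+q\varepsilon+1)}e^{-\psi}dV
\]
as soon as the right hand side is finite. Generically surjective homomorphisms were treated in [S78, D82]. Ji ([J11]), whose paper is our starting point, treated generically exact sequences and posed the problem as that of characterizing the image of $\Phi$. The conditions in these theorems are sufficient but not necessary. For $g=(z_1^2,z_2^2)$ on the ball of $\C^2$, for instance, Skoda's integral diverges already for $f=g_1$.

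In this paper we characterize the image when $\Omega\Subset\C^n$ is strictly pseudoconvex with smooth boundary and $\Phi$ is holomorphic near $\ov\Omega$. Let $\delta$ be comparable to the boundary distance. Let $B(a,1)\Subset\Omega$ be the ellipsoid centred at $a$ whose radii are of order $\delta(a)$ in the complex normal direction and $\delta(a)^{1/2}$ in the other directions. Put
\[
\cD f(a)=\inf\big\{\max\nolimits_{\ov B(a,1)}|h|:\ h\text{ is holomorphic and }\Phi h=f\text{ near }\ov B(a,1)\big\}.
\]
In section 4 we prove the following (theorem 4.2).

\medskip
\emph{Let $1\le p<\infty$ and $\alpha>-1$. The equation $\Phi h=f$ has a holomorphic solution in $L^p(\delta^\alpha dV)$ if and only if $\cD f\in L^p(\delta^\alpha dV)$. The least norm of a solution is comparable to the norm of $\cD f$.}
\medskip

Nothing is assumed about the rank of $\Phi$, its degeneracy locus or any curvature. The result follows from an extension theorem for arbitrary coherent quotients of $\cO^r$ (theorem 4.1). Extension from submanifolds transversal to the boundary is classical ([He72, B85]). The closest earlier results of which we are aware are those of Alexandre and Mazzilli. They used local conditions on such ellipsoids for extension from singular hypersurfaces ([AM15]) and for division by two functions ([AM13]).

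Because the criterion has no loss, it applies to a problem in operator theory. Let $I$ be a submodule of $\C[z]^r$, and let $S_j$ be the compression of multiplication by $z_j$ to the orthogonal complement of $I$ in a Hilbert space of holomorphic functions on the ball. The quotient is called $p$-essentially normal if all $[S_i^*,S_j]$ belong to the Schatten class $\cC_p$. Arveson ([Ar05]) conjectured this for graded $I$ in the Drury--Arveson space and $p>n$. Douglas ([Do06]) predicted the range $p>d$, where $d$ is the dimension of the zero set, and raised the problem for Bergman spaces, where it makes sense for arbitrary ideals. His aim was an analytic index theory on singular varieties.

The known cases include graded modules in low dimension ([GW08]), principal ideals ([DW11, FX13, DGW22]), and varieties which are smooth and transversal at the boundary ([EE15, DTY16, DW17]). Shalit ([Sh11]) related the conjecture to division with norm control. A proof of the homogeneous case has recently been posted by Ding, Fang and Tang ([DFT26]); we do not use it. In section 5 we prove the general statement (theorem 5.2 and corollary 5.3).

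\medskip
\emph{For every nonzero ideal $I\subseteq\C[z_1,\dots,z_n]$, the quotients of the Hardy space and of all weighted Bergman spaces of the ball by the closure of $I$ are $p$-essentially normal for $p>d$. The same holds in the Bergman space of any smoothly bounded strictly pseudoconvex domain, for every submodule generated by finitely many vector-valued functions holomorphic near the closure.}
\medskip

The main new ingredient is a free resolution adapted to the boundary (theorem 2.4). It is highly nonminimal, its Hermitian structures degenerate at $\partial\Omega$, and it is exact with \emph{uniform} bounds on all the ellipsoids. To construct it we pass to flat limits of rescaled modules and use privileged neighbourhoods in the manner of Douady ([Dy66]). The resulting structures need not have the positivity required in [J11]. They satisfy instead a one-sided growth condition, which the weighted kernels of Berndtsson and Andersson ([BA82]) absorb. A diagram chase, of the kind used for the Koszul complex in [KT71], then gives the main estimate (theorem 3.2). The idea of deducing essential normality from an extension theorem is taken from [DTY16, DW17].

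\section*{\normalsize 1. Geometry Near the Boundary}

Throughout, $\Omega\Subset\C^n$ is a strictly pseudoconvex domain with $C^\infty$ boundary. Forn\ae ss' embedding of $\Omega$ into a strictly convex domain ([Fo76]) and Hefer's lemma provide the following data. There is a connected Stein neighbourhood $X$ of $\ov\Omega$ with a smooth strictly plurisubharmonic defining function $\rho$ for $\Omega$. There is also a smooth map $H(\zeta,z)$ from $X\times X$ to $\C^n$, holomorphic in $z$, such that $H(\zeta,\zeta)=\partial\rho(\zeta)$ and, for some $c>0$,
\begin{equation}
2\operatorname{Re}\sum H_j(\zeta,z)(\zeta_j-z_j)\ge\rho(\zeta)-\rho(z)+c|\zeta-z|^2 .
\end{equation}
We shrink $X$ finitely many times without comment. We put $\delta=-\rho$, normalized so that $\delta\le\frac12$. For $z,\zeta\in\ov\Omega$, $a\in\Omega$ and $\xi\in\C^n$ set
\begin{gather*}
\sigma(z,\zeta)=\delta(z)+\delta(\zeta)+|z-\zeta|^2+|\partial\rho(z)(z-\zeta)|+|\partial\rho(\zeta)(z-\zeta)|,\\
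\|\xi\|_a^2=\Lambda\Big(\frac{|\xi|^2}{\delta(a)}+\frac{|\partial\rho(a)\xi|^2}{\delta(a)^2}\Big),\qquad B(a,t)=\{z:\|z-a\|_a<t\}.
\end{gather*}
The constant $\Lambda$ is chosen so large that $\ov B(a,2)\subset\Omega$ and that, for $z\in\ov B(a,2)$, the ratios $\delta(z)/\delta(a)$ and $\|\xi\|_z/\|\xi\|_a$ lie in $[\frac12,2]$. This metric is comparable to $\omega=-\sqrt{-1}\partial\db\log\delta$, and its volume form is comparable to
\[
d\lambda=\delta^{-n-1}dV .
\]
For $s>n$ let $d\mu_s=\delta^sd\lambda$, and let $A^p_s$ be the space of holomorphic functions in $L^p(\mu_s)$. Let $\mu_n$ be surface measure on $\partial\Omega$, and let $A^p_n$ be the Hardy space $H^p(\Omega)$.

We write $\lesssim$ and $\approx$ for inequalities up to constants independent of the points and functions involved. Since $\partial\rho$ is Lipschitz, we have, with $\sigma=\sigma(z,\zeta)$,
\begin{equation}
\sigma(z,a)\lesssim\sigma(z,\zeta)+\sigma(\zeta,a),\qquad \|z-\zeta\|_\zeta\lesssim\frac{\sigma}{\delta(\zeta)},
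\end{equation}
\begin{equation}
\|\xi\|_\zeta\lesssim\Big(\frac{\delta(z)}{\sigma}\Big)^{1/2}\frac{\sigma}{\delta(\zeta)}\,\|\xi\|_z .
\end{equation}
For (3), note that $\|\xi\|_z\le1$ gives $|\xi|\lesssim\delta(z)^{1/2}$ and $|\partial\rho(\zeta)\xi|\lesssim(\sigma\delta(z))^{1/2}$. By (2), $\sigma(\cdot,\zeta)$ varies by a bounded factor on each $B(a,2)$. Using $\rho$ and $\operatorname{Im}\partial\rho(z)(z-\zeta)$ as two of the real coordinates near the boundary, one gets the usual volume bound
\begin{equation}
\mu_s\{\zeta:\sigma(z,\zeta)\le t\}\lesssim t^s\qquad(s\ge n,\ z\in\ov\Omega).
\end{equation}

Our estimates are expressed through the kernels
\[
k_{\beta,N}(z,\zeta)=\delta(z)^\beta\,\delta(\zeta)^N\,\sigma(z,\zeta)^{-\beta-N}.
\]

\st{Lemma 1.1.} If $\beta\in\{0,\frac12\}$ and $N>L>n$, then
\[
\int_\Omega k_{\beta,N}(z,\zeta)\,k_{1/4,L}(\zeta,a)\,d\lambda(\zeta)\lesssim k_{\beta/2,L}(z,a).
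\]

\pf Let $R=\sigma(z,a)$ and let $c>0$ be small. Where $\sigma(z,\zeta)\le cR$, we have $\sigma(\zeta,a)\gtrsim R$ by (2). We split this region into the sets $\sigma(z,\zeta)\approx t$, with $t$ dyadic. By (4) it contributes at most a constant times
\[
\delta(z)^\beta\delta(a)^LR^{-L-1/4}\sum_{\delta(z)\lesssim t\lesssim R}t^{1/4-\beta}\lesssim k_{\beta/2,L}(z,a).
\]
Elsewhere $\sigma(z,\zeta)\gtrsim R+\sigma(\zeta,a)$. Splitting according to $\sigma(\zeta,a)\approx t$ gives the bound
\[
\delta(z)^\beta\delta(a)^L\sum_t t^{N-L}(R+t)^{-N-\beta}\lesssim k_{\beta,L}(z,a)\le k_{\beta/2,L}(z,a).
\]
\eop

For an analytic subset $Z$ of $X$, let $\Omega_Z=\{a\in\Omega:\ov B(a,1)\cap Z\ne\emptyset\}$.

\st{Lemma 1.2.} Let $d=\dim(Z\cap\Omega)$. For $z\in\ov\Omega$ and $0<\eta\le t$,
\[
\lambda\{a\in\Omega_Z:\ \eta\le\delta(a)\le2\eta,\ \sigma(z,a)\le t\}\lesssim(t/\eta)^d .
\]

\pf Only finitely many irreducible components of $Z$ meet $\Omega$, so we may assume that $Z$ is irreducible of dimension $d$. For each $y$ we have $\lambda\{a:y\in B(a,2)\}\lesssim1$, which settles the case $d=0$.

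Let $d\ge1$. Lelong's inequality gives $\int_{Z\cap B(a,2)}\omega^d\gtrsim1$ for $a\in\Omega_Z$. By Fubini's theorem it suffices to bound the integral of $\omega^d$ over $Z\cap\{\delta\approx\eta,\ \sigma(z,\cdot)\lesssim t\}$. The function $u=2\rho+(\rho^2+\eta^2)^{1/2}$ is plurisubharmonic, and where $\delta\approx\eta$ we have
\[
\omega^d\lesssim\eta^{-d}\sqrt{-1}\partial\db u\wedge(\sqrt{-1}\partial\db\rho)^{d-1}.
\]

Suppose first that $t$ is small. We may assume $\delta(z)\le t$. Take affine coordinates $w$ centred at $z$ in which $|\xi|^2/t+|\partial\rho(z)\xi|^2/t^2$ is the Euclidean form. The region of integration lies in a fixed ball $|w|\le R$, and $|u|+|\rho|\lesssim t$ on $|w|\le2R$. By the Chern--Levine--Nirenberg inequality, the integral is at most a constant times $(t/\eta)^d$ times the $w$-volume of $Z\cap\{|w|\le2R\}$.

By Wirtinger's formula, this volume is the sum of the volumes of the projections to the coordinate $d$-planes, counted with multiplicity. It is bounded independently of $z$ and $t$, because in a fixed compact set the number of isolated intersection points of $Z$ with an affine subspace is uniformly bounded ([G68]). If $t$ is not small, we apply the same inequality on a fixed neighbourhood of $\ov\Omega$. \eop

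\st{Definition 1.3.} Let $E$ be a finite-dimensional normed space. A continuous family $(|\cdot|_a)_{a\in\Omega}$ of Hermitian norms on $E$ is a \emph{tempered structure} if, for some $\kappa\ge0$,
\begin{equation}
\delta(a)^\kappa|e|\lesssim|e|_a\lesssim|e|,\qquad |e|_z\lesssim\Big(\frac{\sigma(z,a)}{\delta(a)}\Big)^\kappa|e|_a .
\end{equation}

Such a structure varies by a bounded factor on each $B(a,2)$. It is essential that the last inequality in (5) contains no negative power of $\delta(z)$.

\section*{\normalsize 2. Uniform Local Division}

Let $\cS\subseteq\cO_X^r$ be a coherent subsheaf. By Cartan's theorem A, we may assume that it is generated by the columns $g_1,\dots,g_m$ of a holomorphic matrix $g$. Let $W_D\subseteq\cO(X)^r$ be the span of the sections $z^\alpha g_i$ with $|\alpha|\le D$. We fix a compact neighbourhood $X'\subset X$ of $\ov\Omega$. We write $\B$ for the unit ball of $\C^n$ and $\|\cdot\|_U$ for the supremum norm on $U$.

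\st{Definition 2.1.} A \emph{$\kappa$-scaling} consists of a number $\delta\in(0,1]$, a point $a$, and matrices $A\in GL_n(\C)$, $J\in GL_r(\C)$ such that
\[
a+A\ov\B\subseteq X',\qquad\|A\|\le\kappa\delta^{1/2},\qquad\|A^{-1}\|+\|J\|+\|J^{-1}\|\le\kappa\delta^{-\kappa}.
\]
We then put $F^\sharp(w)=JF(a+Aw)$, and denote by $\cS^\sharp$ the sheaf generated by $g^\sharp$.

\medskip
We first divide with a polynomial loss, and afterwards remove the loss.

\st{Lemma 2.2.} Given $\kappa$, there is $b_0$ with the following property. For every $\kappa$-scaling, each bounded section $F$ of $\cS^\sharp$ on $\B$ equals $g^\sharp h$ on $\frac12\B$, with $h$ holomorphic and $\|h\|_{\frac12\B}\lesssim\delta^{-b_0}\|F\|_\B$.

\pf We work in the original coordinates, which costs only a power of $\delta$. Extend $\Theta_1=g$ to an exact sequence of holomorphic matrices $\Theta_1,\dots,\Theta_{n+1}$ near $X'$. By Malgrange's theorems ([M66, Ch.\ VI], [T72, Ch.\ VI]), the sequence remains exact on $C^\infty$ sections, and each $\Theta_k$ has closed range there. By the open mapping theorem, for each $l$ there is $l'$ such that every compactly supported $y$ in the range has a preimage with $C^l(X')$ norm $\lesssim\|y\|_{C^{l'}}$.

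Take rescalings $\chi_1,\dots,\chi_{n+1}$ of fixed cut-off functions. They are supported in $a+A\B$, equal to $1$ on $U=a+A(\frac34\B)$, and satisfy $\chi_k=1$ near $\operatorname{supp}\chi_{k+1}$. Solve successively
\[
\Theta_1h_1=\chi_1F,\qquad\Theta_{k+1}h_{k+1}=\chi_{k+1}\db h_k\quad(1\le k\le n).
\]
This is possible because $\Theta_k(\chi_{k+1}\db h_k)=0$. Only finitely many derivatives are involved. Hence all the $h_k$ are bounded by $\sup|F|$ times a fixed negative power of $\delta$.

On the convex set $U$, use H\"ormander's $L^2$ estimate to solve $\db y_{n+1}=h_{n+1}$ and then $\db y_k=h_k-\Theta_{k+1}y_{k+1}$ for $k=n,\dots,2$. Then $h=h_1-\Theta_2y_2$ is holomorphic on $U$ and $gh=F$. The mean value inequality gives the bound. \eop

\st{Lemma 2.3.} Given $\kappa$ and $t\in(0,1]$, there are $D$, $t'>0$ and $C$ with the following property. For every $\kappa$-scaling, each bounded section $F$ of $\cS^\sharp$ on $t\B$ is, on $t'\B$, a finite sum $\sum h_jG_j^\sharp$ with $G_j\in W_D$, $h_j$ holomorphic and
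\begin{equation}
\sum\|h_j\|_{t'\B}\,\|G_j^\sharp\|_\B\le C\|F\|_{t\B}.
\end{equation}

\pf Suppose not. For each large integer $\nu$, choose a scaling for which the assertion fails with $D=C=1/t'=\nu$. Fix a free ultrafilter on the integers. Limits are taken along it, and ``almost all $\nu$'' means all $\nu$ in some member of it. We obtain a contradiction by finding fixed $D,t',C$ which work for almost all $\nu$.

If $\lim\delta_\nu>0$, then $a_\nu$ converges, and $A_\nu,J_\nu$ converge to invertible matrices. Cartan's theorem B and the open mapping theorem, on a small fixed ball about $\lim a_\nu$, give (6) with $D=0$. So assume $\lim\delta_\nu=0$.

For a sequence $x=(x_\nu)$ of numbers or of bounded functions on $\B$, put
\[
\ord x=\lim\frac{\log\|x_\nu\|_\B}{\log\delta_\nu}\in[-\infty,+\infty].
\]
Let $\cP$ be the ring of sequences of polynomials in $w$ which have bounded degree and order $>-\infty$. Let $\cG=\sum_i\cP g_i^\sharp$. The Taylor polynomial of degree $k$ approximates $g_i^\sharp$ on $\B$ with error $O(\|J\|\|A\|^{k+1})$. Consequently every element of $\cG+\cP^r$ can be approximated to arbitrarily high order by elements of $\cP^r$.

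\medskip
Step 1. \emph{The limit module.} Let $\V$ be the ring of bounded numerical sequences modulo those of positive order. Its nonzero elements have order $0$, and of any two elements one divides the other. So $\V$ is a valuation domain. Its residue map is the limit $\V\to\C$, which we indicate by a bar.

Let $I\subseteq\V[w]^r$ consist of the classes of those $p\in\cP^r$ which have bounded coefficients and satisfy $\ord(p-G)>0$ for some $G\in\cG$. This is a $\V[w]$-submodule. If $0\ne c\in\V$ and $cp\in I$, then $p\in I$, since division by $c$ preserves $\cG$ and preserves orders.

Let $I_k$ be the set of elements of $I$ of degree at most $k$. The quotient $\V[w]^r_{\le k}/I_k$ is finitely generated and torsion free, hence free. Therefore $I_k$ is free of finite rank, and $I_k\otimes_\V\C$ embeds in $\C[w]^r_{\le k}$. After homogenization, $\bigoplus_kI_k\otimes\C$ is a graded submodule of $\C[w_0,w]^r$, so it is finitely generated. Choose finitely many nonzero $p_j\in I_{d_j}$ whose limits generate it.

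Fix a monomial order on $\V[w]^r$ which refines the degree. By Dickson's lemma, we can enlarge the finite list $(p_j)$ so that the leading monomial of each nonzero element of $I$ is divisible by that of some $p_j$. By Nakayama's lemma, the maps
\[
\bigoplus_j\V[w]_{\le k-d_j}\longrightarrow I_k,\qquad(q_j)\longmapsto\sum q_jp_j,
\]
are onto. They split because $I_k$ is free, so their kernels commute with $\otimes_\V\C$. Thus \emph{every polynomial relation among the $\bar p_j$ lifts to a relation among the $p_j$ over $\V[w]$.}

Represent $p_j$ by an element of $\cP^r$, using the zero sequence for each coefficient which is zero in $\V$. Choose $G_j\in\cG$ and a number $\gamma>0$ with $\ord(G_j-p_j)\ge\gamma$ for all $j$.

\medskip
Step 2. \emph{Approximate division.} We claim that for every $e\in\cG$ and every real $b$ there are $q_j\in\cP$ with
\begin{equation}
\ord q_j\ge\ord e,\qquad\ord\Big(e-\sum q_jG_j\Big)\ge b .
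\end{equation}
Call an element of $\cP^r$ reduced if none of its monomials is divisible by the leading monomial of a $p_j$. Let $e\in\cG+\cP^r$ have finite order, and choose $p\in\cP^r$ with $\ord(e-p)\ge\ord e+\gamma$. The polynomial division algorithm gives $p=\sum q_jp_j+x$ with $x$ reduced. It takes a number of steps independent of $\nu$, and it divides only by leading coefficients, which have order $0$. So $q_j$ and $x$ have order at least $\ord e$. The error $e-\sum q_jG_j-x$ lies in $\cG+\cP^r$ and has order at least $\ord e+\gamma$.

Now start with $e\in\cG$ and repeat this finitely many times. We obtain
\[
e-\sum q_jG_j=x+e',\qquad x\text{ reduced},\quad\ord q_j\ge\ord e,\quad\ord e'\ge b .
\]
If $\ord x<b$, then $x/\|x\|_\B$ differs from an element of $\cG$ by a sequence of positive order. It then defines a nonzero reduced element of $I$, contrary to the choice of the $p_j$. So $\ord x\ge b$, and (7) follows.

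\medskip
Step 3. \emph{Exact relations.} In this step, orders of holomorphic coefficients are measured on $\frac12\B$. Let $G$ and $\bar p$ be the matrices with columns $G_j$ and $\bar p_j$. Apply (7) with $b=b_0+1$ to the columns of $g^\sharp$, and apply lemma 2.2 to the errors. We get $g^\sharp=Gq+g^\sharp h$ with $\ord h\ge1$, whence
\[
g^\sharp=Gq(1-h)^{-1}\quad\text{on }\tfrac12\B .
\]
So $G_\nu$ generates $\cS^\sharp_\nu$ on $\frac12\B$ for almost all $\nu$. Using lemma 2.2 again, we find $b_1$ such that every $e\in\cG$ equals $Gh$ on $\frac12\B$ with $\ord h\ge\ord e-b_1$.

Let $\bar Y$ be a polynomial matrix whose columns generate the relations among the $\bar p_j$. By flatness of $\C\{w\}$ over $\C[w]$, they also generate the analytic relations at $0$. By step 1, $\bar Y$ is the limit of a matrix $Y'$ over $\cP$ with $\ord(GY')>0$. Apply (7) with $b=b_1+1$ to the columns of $GY'$, and divide the errors by $G$ as above. This gives $GY'=GY''$ with $\ord Y''>0$. The holomorphic matrices $Y=Y'-Y''$ therefore satisfy
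\begin{equation}
G_\nu Y_\nu=0,\qquad\varepsilon_\nu:=\|G_\nu-\bar p\|_{\frac12\B}+\|Y_\nu-\bar Y\|_{\frac12\B}\longrightarrow0 .
\end{equation}

\medskip
Step 4. \emph{The uniform bound.} We use Cartan's theorem on privileged neighbourhoods ([C44]). For a matrix $\Theta$ of germs at $0$, it provides arbitrarily small polydiscs $\Delta$, in suitable linear coordinates, with the following property: every bounded holomorphic $y$ on $\Delta$ whose germ lies in the image of $\Theta$ equals $\Theta x$, with $\|x\|_\Delta\le C\|y\|_\Delta$. Choose such a $\Delta\subseteq\frac t4\B$ for $\bar p\oplus\bar Y$. The norms below are taken on $\Delta$.

Let $F$ be a bounded section of $\cS_\nu^\sharp$ on $t\B$. By theorem B, the equation $G_\nu h=F$ has a bounded holomorphic solution on $\Delta$. Given any such $h$, we can write $\bar ph=\bar ph'$ and then $h-h'=\bar Yx$, where
\[
\|h'\|\le C\|\bar ph\|\le C\|F\|+C\varepsilon_\nu\|h\|,\qquad\|x\|\le C'\|h\|.
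\]
By (8), $h-Y_\nu x=h'+(\bar Y-Y_\nu)x$ is another solution. For almost all $\nu$ its norm is at most $C\|F\|+\frac12\|h\|$. So the infimum of the norms of the solutions is at most $2C\|F\|$.

The $G_{j,\nu}$ are uniformly bounded on $\B$ and belong to $W_D^\sharp$ for a fixed $D$. Hence (6) holds for almost all $\nu$, with fixed constants and $t'\B\subseteq\Delta$. This is the required contradiction. \eop

\st{Theorem 2.4.} Let $E_0=\C^r$ carry the Euclidean norm, and put $\cS_1=\cS$ and $t_0=\frac14$. For $1\le k\le n$ there are a finite-dimensional space $E_k$ with a tempered structure, a holomorphic map $\Phi_k:X\to\operatorname{Hom}(E_k,E_{k-1})$, and a radius $0<t_k\le t_{k-1}/4$, such that:

1. the image sheaf of $\Phi_k$ is $\cS_k$, where $\cS_k=\operatorname{Ker}\Phi_{k-1}$ for $k\ge2$;

2. $|\Phi_k(z)e|_z\lesssim|e|_z$ for $z\in\Omega$;

3. for every $a\in\Omega$, each square integrable section $F$ of $\cS_k$ on $B(a,t_{k-1}/4)$ equals $\Phi_ku$ on $B(a,t_k)$, where $u$ is holomorphic, depends linearly on $F$, and
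\[
\int_{B(a,t_k)}|u|_a^2\,d\lambda\lesssim\int_{B(a,t_{k-1}/4)}|F|_a^2\,d\lambda .
\]

\pf Suppose that $E_{k-1}$, $\cS_k$ and $t_{k-1}$ have been constructed. For $a\in\Omega$ take $\delta=\delta(a)$, choose $A$ with $a+A\B=B(a,1)$, and choose $J$ with $|Je|=|e|_a$ on $E_{k-1}$. By (5) this is a $\kappa$-scaling, with $\kappa$ independent of $a$. Apply lemma 2.3 to $\cS_k$ with $t=t_{k-1}/8$, and set
\[
E_k=W_D,\qquad\Phi_k(z)G=G(z),\qquad|G|_a^2=\int_\B|G^\sharp|^2dV,\qquad t_k=\min\{t,t'\}.
\]
Property 1 is clear, and property 2 is the mean value inequality. Property 3 follows from (6) with $u=\sum h_jG_j$. Taking the solution of least $L^2$ norm makes $u$ linear in $F$.

It remains to check (5). Fix any norm $|\cdot|$ on $W_D$. Clearly $|G|_a\lesssim|G|$. By compactness and the identity theorem, there is $l_0$ such that the $l_0$-jet of $G$ at each point of $X'$ has norm $\gtrsim|G|$. Cauchy's estimates then give $|G|_a\gtrsim\delta(a)^b|G|$ for some $b$.

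Let $G_l$ be the Taylor polynomial of $G$ at $a$ of degree $l\ge2b$. For $y\in X'$ we have
\begin{gather*}
|G_l(y)|_a\lesssim(1+\|y-a\|_a)^l\,|G|_a,\\
|G(y)-G_l(y)|_a\lesssim|y-a|^{l+1}|G|\lesssim\|y-a\|_a^{l+1}\,|G|_a .
\end{gather*}
Take $y\in B(z,1)$, and use (2) together with (5) for $E_{k-1}$. This gives $|G(y)|_z\lesssim(\sigma(z,a)/\delta(a))^{\kappa'}|G|_a$ for some $\kappa'$. Averaging over $y$ proves (5) for $E_k$. \eop

\section*{\normalsize 3. The Main Estimate}

Fix $L>n$. For a function $\psi\ge0$ with $\int\psi\,\delta^Ld\lambda<\infty$, we write
\[
\psi_\beta(z)=\int_\Omega k_{\beta,L}(z,a)\,\psi(a)\,d\lambda(a).
\]
Then $\psi_{1/4}\le\psi_0=O(\delta^{-L})$, and both functions vary by a bounded factor on each $B(a,2)$. A vector-valued form is measured at $z$ with the metric $\|\cdot\|_z$ and the given tempered structure.

\st{Lemma 3.1.} Let $E$ carry a tempered structure. There is a linear integral operator $K$, independent of $\psi$, with the following property. If $\phi$ is a continuous $\db$-closed $E$-valued $(0,q)$-form on $\Omega$, with $q\ge1$ and $|\phi|\le\psi_{1/4}$, then $K\phi$ is continuous, $\db K\phi=\phi$, and
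\[
|K\phi|\lesssim\psi_{1/4}\ \text{ if }q\ge2,\qquad|K\phi|\lesssim\psi_0\ \text{ if }q=1 .
\]

\pf Put $\eta=\zeta-z$ and $\sigma=\sigma(z,\zeta)$, and write $\|\eta\|_\zeta^2=\sum m_{jk}(\zeta)\eta_j\ov\eta_k$. Define
\[
v=\delta(\zeta)+\sum H_j\eta_j,\qquad\theta=\frac1{\delta(\zeta)}\sum H_jd\eta_j,\qquad\alpha=\sum m_{jk}(\zeta)\ov\eta_kd\eta_j .
\]
By (1), $|v|\approx\sigma$. The weighted Koppelman formula ([BA82], [A03]) states that $\phi=\db K\phi+K\db\phi$ for compactly supported $(0,q)$-forms with $q\ge1$. Here $K$ acts componentwise, and its kernel is a linear combination, with constant coefficients, of the forms
\begin{equation}
\Big(\frac{\delta(\zeta)}v\Big)^{N+n-j}(\db\theta)^{n-j}\wedge\frac{\alpha\wedge(\db\alpha)^{j-1}}{\|\eta\|_\zeta^{2j}},\qquad1\le j\le n .
\end{equation}
The operator $\db$ in (9) acts on both variables, and $N$ is any positive integer. There is no projection term because $\theta$ is holomorphic in $z$. By regularization, the formula holds when $\phi$ and $\db\phi$ are merely continuous.

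We first measure all differentials, including the $d\ov z_j$, in the metric at $\zeta$. A Euclidean unit covector then has norm $\lesssim\delta(\zeta)^{1/2}$, and $\partial\rho(\zeta)$ has norm $\lesssim\delta(\zeta)$. It follows that the first derivative of $(m_{jk})$ has bounded norm. Since $H=\partial\rho(\zeta)+O(|\eta|)$, we get
\[
\|\alpha\|\lesssim\|\eta\|_\zeta,\qquad\|\db\alpha\|\lesssim1+\|\eta\|_\zeta,\qquad\|\db\theta\|\lesssim1+\frac{|\eta|}{\delta(\zeta)^{1/2}}\lesssim\frac\sigma{\delta(\zeta)} .
\]
So (9) has norm $\lesssim(1+\|\eta\|_\zeta^{1-2n})(\delta(\zeta)/\sigma)^N$.

Next we pass to the norms at $z$. We use the dual of (3) for each of the $q-1$ differentials $d\ov z_j$, and (5) for the values in $E$. With $N'=N-n-\kappa$, the result is
\begin{equation}
|K\phi(z)|\lesssim\int_\Omega\big(1+\|\eta\|_\zeta^{1-2n}\big)\,k_{\beta,N'}(z,\zeta)\,|\phi(\zeta)|\,d\lambda(\zeta),
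\end{equation}
where $\beta=\frac12$ if $q\ge2$ and $\beta=0$ if $q=1$. Choose $N$ so that $N'>L+n$. The region $\|\eta\|_\zeta\le1$ contributes $\lesssim\psi_{1/4}(z)$, and lemma 1.1 bounds the rest as required.

Finally, let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The forms $\db\chi(j\delta)$ are uniformly bounded in our metric, and $|\phi|=O(\delta^{-L})$. So we may apply the Koppelman formula to $\chi(j\delta)\phi$ and let $j\to\infty$. The convergence is locally uniform by (10), and we obtain $\db K\phi=\phi$. \eop

For $f\in\Gamma(\Omega,\cO^r/\cS)$ we define the local quotient norm
\[
\cN f(a)=\inf\big\{\max\nolimits_{\ov B(a,1)}|F|:\ F\text{ is a holomorphic representative of }f\text{ near }\ov B(a,1)\big\}.
\]
It is finite by theorem B, and it is upper semicontinuous. From now on
\[
Z=\operatorname{supp}(\cO^r/\cS),\qquad d=\dim(Z\cap\Omega).
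\]
Note that $\cN f$ vanishes outside $\Omega_Z$.

\st{Theorem 3.2.} Let $L>n$. Every $f\in\Gamma(\Omega,\cO^r/\cS)$ with $\int\cN f\,\delta^Ld\lambda<\infty$ has a representative $Tf\in\cO(\Omega)^r$, depending linearly on $f$, such that
\begin{equation}
|Tf(z)|\lesssim\int_\Omega\Big(\frac{\delta(a)}{\sigma(z,a)}\Big)^L\cN f(a)\,d\lambda(a).
\end{equation}

\pf Put $\psi=\cN f$. We use the resolution of theorem 2.4.

\medskip
Step 1. \emph{Local liftings.} Let $\tau=t_n/10$, and take a maximal set of points $c\in\Omega$ for which the sets $B(c,\tau/10)$ are disjoint. Then the $B(c,\tau/2)$ cover $\Omega$, and the $B(c,\tau)$ have bounded overlap. Let $(\chi_c)$ be a partition of unity subordinate to the latter cover, with $\|d\chi_c\|\lesssim1$.

We consider ordered tuples $(c_0,\dots,c_k)$ with $\bigcap B(c_i,\tau)\ne\emptyset$. For such a tuple $\|c_0-c_i\|_{c_i}<5\tau$. Hence $B(c_0,t/4)\subseteq B(c_i,t)$ whenever $t_n\le t\le1$.

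Let $u^0_c$ be the representative of $f$ on $B(c,t_0)$ of least $L^2(\lambda)$ norm, and call this norm $x_c$. It depends linearly on $f$. For $a\in B(c,\tau)$ we have $B(c,t_0)\subseteq B(a,1)$, so
\begin{equation}
x_c\lesssim\int_{B(c,\tau)}\psi\,d\lambda .
\end{equation}

Let $\check d$ be the \v Cech coboundary. For $k=1,\dots,n$, property 3 yields holomorphic $E_k$-valued functions $u^k_{c_0\cdots c_k}$ on $B(c_0,t_k)$ with
\[
\Phi_ku^k=\check du^{k-1},\qquad\|u^k_{c_0\cdots c_k}\|_{L^2(\lambda)}\lesssim x_{c_0}+\dots+x_{c_k}.
\]
Indeed, $(\check du^{k-1})_{c_0\cdots c_k}$ is defined on $B(c_0,t_{k-1}/4)$ and is a section of $\cS_k$ there. For $k=1$ this holds because the $u_c^0$ all represent $f$. For $k\ge2$ it holds because $\Phi_{k-1}\check du^{k-1}=\check d\check du^{k-2}=0$.

Define smooth $E_k$-valued $(0,k)$-forms on $\Omega$ by
\[
U_k=\sum u^k_{c_0\cdots c_k}\,\chi_{c_0}\,\db\chi_{c_1}\wedge\dots\wedge\db\chi_{c_k}.
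\]
From $\sum\chi_c=1$, $\sum\db\chi_c=0$, (12) and the mean value inequality, we obtain
\begin{equation}
\db U_k=\Phi_{k+1}U_{k+1}\quad(0\le k<n),\qquad|U_k|\lesssim\psi_{1/4}\quad(0\le k\le n).
\end{equation}

\medskip
Step 2. \emph{Global correction.} Using lemma 3.1 for each $E_k$, put
\[
V_n=KU_n,\qquad V_k=K(U_k-\Phi_{k+1}V_{k+1})\quad(n>k\ge1),\qquad Tf=U_0-\Phi_1V_1 .
\]
By descending induction, (13) and $\Phi_{k+1}\Phi_{k+2}=0$ show that each $U_k-\Phi_{k+1}V_{k+1}$ is $\db$-closed. Property 2 and lemma 3.1 give $|V_k|\lesssim\psi_{1/4}$ for $k\ge2$, and then $|V_1|\lesssim\psi_0$. So $Tf$ is holomorphic, linear in $f$, and satisfies (11).

\medskip
Step 3. \emph{$Tf$ represents $f$.} On a small ball, a current of positive degree whose $\db$ is smooth is the sum of a smooth form and a $\db$-exact current. Descending from $k=n$, we therefore find currents $Y_k$, $2\le k\le n$, such that $V_k+\Phi_{k+1}Y_{k+1}-\db Y_k$ is smooth. Terms with index $n+1$ are omitted. Then $V_1+\Phi_2Y_2$ is a distribution with smooth $\db$, so it is smooth.

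Hence $\Phi_1V_1$ is locally $\Phi_1$ applied to a smooth function. On $B(c,\tau)$ the same is true of $U_0-u_c^0=\sum_b\chi_b(u_b^0-u_c^0)$. Taking holomorphic parts of Taylor series, we see that each germ of $Tf-u^0_c$ belongs to the formal completion of $\cS$. By Krull's intersection theorem it belongs to $\cS$. \eop

\section*{\normalsize 4. Extension and Division Theorems}

\st{Theorem 4.1.} Let $\cS\subseteq\cO^r$ be coherent near $\ov\Omega$ and let $1\le p<\infty$. Suppose that $s>n$, or that $s=n$ and $d<n$. A section $f\in\Gamma(\Omega,\cO^r/\cS)$ has a representative in $(A^p_s)^r$ if and only if $\cN f\in L^p(\delta^sd\lambda)$, and
\begin{equation}
\inf\big\{\|F\|_{A^p_s}^p:\ F\text{ represents }f\big\}\approx\int_\Omega(\cN f)^p\,\delta^sd\lambda .
\end{equation}
The infimum is attained, up to a constant factor, by a linear operator.

\pf If $F$ represents $f$, then
\begin{equation}
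\cN f(a)^p\le\max\nolimits_{\ov B(a,1)}|F|^p\lesssim\int_{B(a,2)}|F|^pd\lambda .
\end{equation}
For the converse we use theorem 3.2 with $L>s+1$. It applies because $\delta^sd\lambda$ has finite mass on $\Omega_Z$, by lemma 1.2.

Let $s>n$. One half of (14) follows from (15) and Fubini's theorem. For small $\varepsilon>0$, (4) gives
\begin{gather*}
\int k_{0,L}(z,a)\,\delta(a)^{-\varepsilon}d\lambda(a)\lesssim\delta(z)^{-\varepsilon},\\
\int k_{0,L}(z,a)\,\delta(z)^{s-\varepsilon}d\lambda(z)\lesssim\delta(a)^{s-\varepsilon},
\end{gather*}
and the second bound also holds for $\varepsilon=0$. By Schur's test, $\psi\mapsto\psi_0$ is bounded on $L^p(\mu_s)$. Now (11) gives the other half.

Let $s=n>d$. By lemma 1.2, the measure $\mathbf 1_{\Omega_Z}\delta^nd\lambda$ gives mass $\lesssim t^n$ to each set $\{\sigma(\zeta,\cdot)\le t\}$ with $\zeta\in\partial\Omega$. So it is a Carleson measure, and
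\begin{equation}
\int_{\Omega_Z}|u|^p\delta^nd\lambda\lesssim\int_{\partial\Omega}(u^*)^pd\mu_n ,
\end{equation}
where $u^*$ is the admissible maximal function ([H67], [St72]). The first inequality in (15) and the maximal theorem for $H^p$ give one half of (14).

For the other half put $\psi=\cN f$. If $z$ lies on the inner normal at $\zeta\in\partial\Omega$, close to $\zeta$, then $\psi_0(z)\lesssim\psi_0(\zeta)$ by (2). So it suffices to bound $\psi_0$ in $L^p(\mu_n)$. For $0\le\phi\in L^{p'}(\mu_n)$ we have
\[
\int_{\partial\Omega}\psi_0\,\phi\,d\mu_n=\int_{\Omega_Z}\psi\,u\,\delta^nd\lambda,\qquad u(a)=\delta(a)^{-n}\int_{\partial\Omega}k_{0,L}(\zeta,a)\phi(\zeta)\,d\mu_n(\zeta).
\]
The function $u^*$ is dominated by the Hardy--Littlewood maximal function of $\phi$ for the nonisotropic boundary balls. Since $p'>1$, H\"older's inequality and (16) with exponent $p'$ complete the proof. For $p=1$ one simply uses $u\lesssim\|\phi\|_\infty$. \eop

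\st{Theorem 4.2.} Let $\Phi:E\to E'$ be a homomorphism of Hermitian holomorphic vector bundles near $\ov\Omega$, and let $1\le p<\infty$, $s>n$. A holomorphic section $f$ of $E'$ on $\Omega$ equals $\Phi h$ for a holomorphic $h\in L^p(\mu_s)$ if and only if $\cD f\in L^p(\mu_s)$. In that case $h$ can be chosen to depend linearly on $f$, with
\[
\|h\|_{L^p(\mu_s)}\approx\|\cD f\|_{L^p(\mu_s)},
\]
and every solution has norm $\gtrsim\|\cD f\|_{L^p(\mu_s)}$. Here $\cD f(a)=+\infty$ if there is no solution near $\ov B(a,1)$.

\pf By theorems A and B there is, near $\ov\Omega$, a surjection $\cO^r\to E$ with a holomorphic right inverse. Both maps are bounded on $\ov\Omega$, so we may assume $E=\cO^r$. Let $\cS=\operatorname{Ker}\Phi$. Either of the two conditions implies that $\Phi h=f$ is locally solvable on $\Omega$. The local solutions define a section $\tilde f$ of $\cO^r/\cS$, whose representatives are exactly the solutions. Thus $\cN\tilde f=\cD f$, and theorem 4.1 applies. \eop

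\st{Remarks.} (i) If $E\xrightarrow{\Phi}E'\xrightarrow{\Psi}E''$ is exact as a sequence of sheaves on $\Omega$, then $\Psi f=0$ makes $\cD f$ finite everywhere. Its integrability is then the only obstruction to division.

(ii) Any division theorem, applied on $B(a,2)$, gives an upper bound for $\cD f(a)$ and hence a global $L^p$ theorem. For $\Phi=(g_1,\dots,g_r)$, Skoda's theorem gives
\[
\cD f(a)^2\lesssim\sup_{B(a,2)}|g|^{2q(1+\varepsilon)}\int_{B(a,2)}|f|^2|g|^{-2(q+q\varepsilon+1)}d\lambda .
\]

(iii) The constants in theorem 4.1 can be taken the same for all the domains $\Omega_\varepsilon=\{\rho<\varepsilon\}$ with $\varepsilon\ge0$ small, using $\delta_\varepsilon=\varepsilon-\rho$. Indeed, lemmas 2.2 and 2.3 do not involve the domain. The other estimates use only (1), bounds for derivatives of $\rho$ and $H$, and lower bounds for the Levi form and for $|d\rho|$ near the boundary. In lemma 1.2 one replaces $d$ by $\dim Z$. Since $X$ is connected, $d<n$ implies $\dim Z<n$.

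\section*{\normalsize 5. Applications to the Arveson--Douglas Conjecture}

In this section $\cH=A^2_s$ is one of the following spaces: the Bergman space of $\Omega$ ($s=n+1$), the Hardy space of $\Omega$ ($s=n$), or, when $\Omega=\B$ and $\rho$ is a multiple of $|z|^2-1$, any $A_s^2$ with $s\ge n$. We assume
\begin{equation}
s\ge d+1 .
\end{equation}
This always holds for the Bergman space. It also holds whenever $d<n$, in particular for every nonzero ideal sheaf.

The reproducing kernel $R$ of $\cH$ satisfies
\begin{equation}
|R(z,\zeta)|\lesssim\sigma(z,\zeta)^{-s},
\end{equation}
and $R(\cdot,\zeta)\in C^\infty(\ov\Omega)$ for $\zeta\in\Omega$. This is explicit on the ball, and follows in general from [Fe74, BS76]. By the Henkin--Kerzman--Lieb approximation theorem, these kernel functions are uniform limits of functions holomorphic near $\ov\Omega$. Hence $\cO(\ov\Omega)$ is dense in $\cH$.

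Let $g_1,\dots,g_m\in\cO(\ov\Omega)^r$ generate $\cS$, and let $M$ be the closure of $\sum\cO(\ov\Omega)g_i$ in $\cH^r$. We first show that membership in $M$ is a local condition.

\st{Proposition 5.1.} $M=\{F\in\cH^r:\ F_z\in\cS_z\text{ for all }z\in\Omega\}$.

\pf The right hand side is closed, by the closure of modules theorem, so it contains $M$. Let $F$ belong to it, and take any $F_0\in\cO(\ov\Omega)^r$. Apply theorem 4.1 on $\Omega_\varepsilon$ to the class $f$ of $F_0$, and let $F_\varepsilon$ be the resulting representative. Then $F_0-F_\varepsilon$ is a section of $\cS$ on $\Omega_\varepsilon$, so it belongs to $M$ by theorem B.

Restriction from $A^2_s(\Omega_\varepsilon)$ to $\cH$ is bounded uniformly in $\varepsilon$. This is obvious for $s\ge n+1$ and follows from subharmonicity in the other cases. By remark (iii) above,
\[
\|F_\varepsilon\|_\cH^2\lesssim\int_{\Omega_\varepsilon}(\cN_\varepsilon f)^2\,\delta_\varepsilon^s\,d\lambda_\varepsilon .
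\]
By lemma 1.2, the region $\delta_\varepsilon<\eta$ contributes $O(\eta^{s-\dim Z}\sup|F_0|^2)$, uniformly in $\varepsilon$. Note that $s>\dim Z$.

On the region $\delta_\varepsilon\ge\eta$, and for $\varepsilon$ small in terms of $\eta$, we have $\delta_\varepsilon\approx\delta$ and $\ov B_\varepsilon(a,1)\subset B(a,\frac32)$. Since $F_0-F$ represents $f$ on $\Omega$, this region contributes $\lesssim\|F_0-F\|^2$, as in the proof of theorem 4.1.

Letting $\varepsilon\to0$ and then $\eta\to0$, we get $\operatorname{dist}(F_0,M)\lesssim\|F_0-F\|$. As $F_0$ can be taken arbitrarily close to $F$, we conclude that $F\in M$. \eop

Let $P$ and $Q$ be the orthogonal projections of $L^2(\mu_s)^r$ onto $\cH^r$ and $\cH^r\ominus M$ respectively. For $\varphi\in C(\ov\Omega)$, let $S_\varphi=Q\varphi Q$.

\st{Theorem 5.2.} Assume (17), and let $\varphi,\varphi'$ be Lipschitz functions on $\ov\Omega$. Then
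\[
[Q,\varphi]\in\cC_q\ \text{ for all }q>2d,\qquad S_\varphi S_{\varphi'}-S_{\varphi\varphi'}\in\cC_p\ \text{ for all }p>d .
\]
In particular $[S_{z_i}^*,S_{z_j}]\in\cC_p$ for all $p>d$.

\pf If $Z\cap\Omega$ is empty or has dimension $0$, it is finite, and $Q$ has finite rank by proposition 5.1. So assume $d\ge1$.

\medskip
Step 1. Let $u\in L^2(\mu_s)^r$ satisfy $Qu=0$. Then $Pu\in M$. So for each $a\in\Omega$, the functions $P(\varphi u)$ and $P((\varphi-\varphi(a))u)$ represent the same section of $\cO^r/\cS$. By proposition 5.1, $\|Q\varphi u\|$ is the least norm of a representative of this section. Hence (14) and (15) give
\begin{equation}
\|Q\varphi u\|^2\lesssim\int_{\Omega_Z}\int_{B(a,2)}\big|P\big((\varphi-\varphi(a))u\big)(z)\big|^2d\lambda(z)\,\delta(a)^sd\lambda(a).
\end{equation}
The right hand side is $\|\Gamma u\|^2$, where $\Gamma$ is an integral operator with values in an $L^2$ space of functions of $(a,z)$. By (18), its kern satisfies
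\[
|R(z,\zeta)(\varphi(\zeta)-\varphi(a))|\lesssim\sigma(a,\zeta)^{1/2-s}.
\]

\medskip
Step 2. For $\eta=2^{-j}$, $j\ge2$, let $\Gamma_j$ be the part of $\Gamma$ in which $a$ is restricted to $\Sigma_j=\Omega_Z\cap\{\eta<\delta\le2\eta\}$. For $a\in\Sigma_j$, (4) and $s\ge2$ give
\[
\int\sigma(a,\zeta)^{-s}d\mu_s(\zeta)\lesssim j,\qquad\int\sigma(a,\zeta)^{1-2s}d\mu_s(\zeta)\lesssim\eta^{1-s}.
\]
Lemma 1.2 and (17) give, with a sum over dyadic $t$,
\[
\lambda(\Sigma_j)\lesssim\eta^{-d},\qquad\int_{\Sigma_j}\sigma(a,\zeta)^{1-s}d\lambda(a)\lesssim\sum_{\eta\le t\lesssim1}t^{1-s}(t/\eta)^d\lesssim j\,\eta^{1-s}.
\]
Write $\sigma^{1/2-s}=\sigma^{-s/2}\sigma^{(1-s)/2}$ and apply the Cauchy--Schwarz inequality. We obtain, for the operator norm and the Hilbert--Schmidt norm,
\[
\|\Gamma_j\|^2\lesssim\eta^s\cdot j\cdot j\eta^{1-s}=j^2\eta,\qquad\|\Gamma_j\|_{\cC_2}^2\lesssim\eta^s\cdot\eta^{-d}\cdot\eta^{1-s}=\eta^{1-d}.
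\]
Thus, for $q>2d\ge2$,
\[
\|\Gamma_j\|_{\cC_q}\le\|\Gamma_j\|^{1-2/q}\,\|\Gamma_j\|_{\cC_2}^{2/q}\lesssim j\,2^{-j(1/2-d/q)} .
\]
This is summable in $j$, so $\Gamma\in\cC_q$.

\medskip
Step 3. By (19), $Q\varphi(1-Q)$ is the product of a bounded operator and $\Gamma(1-Q)$, so it lies in $\cC_q$. Applying this to $\ov\varphi$ and taking adjoints gives $(1-Q)\varphi Q\in\cC_q$. Hence $[Q,\varphi]\in\cC_q$, and
\[
S_{\varphi\varphi'}-S_\varphi S_{\varphi'}=Q\varphi(1-Q)\cdot(1-Q)\varphi'Q\in\cC_{q/2}.
\]
\eop

\st{Corollary 5.3.} Let $I\subseteq\C[z_1,\dots,z_n]$ be any nonzero ideal, and let $d$ be the dimension of its zero set in $\B$. Let $\cH$ be the Hardy space of $\B$, or the Bergman space with weight $(1-|z|^2)^\alpha$, $\alpha>-1$. Then $\cH\ominus\ov I$ is $p$-essentially normal for all $p>d$. For $\alpha\ge0$ the same holds for every submodule $I\subseteq\C[z]^r$, with $d$ the dimension of the support of $\C[z]^r/I$ in $\B$.

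\pf Functions in $\cO(\ov\B)$ are uniform limits of polynomials on $\ov\B$. So $\ov I$ is the module $M$ associated with a finite set of generators of $I$. Condition (17) holds in each of the cases listed, and theorem 5.2 applies. \eop

\st{Remarks.} (i) For the Bergman space, theorem 5.2 with $\cS=0$ gives $[P,\varphi]\in\cC_q$ for $q>2n$. The projection onto $M$ is $P-Q$. So the submodule $M$ is itself $p$-essentially normal for $p>n$.

(ii) Let $I\subseteq\C[z]^r$ be graded. On homogeneous polynomials of degree $k$, the Bergman and Drury--Arveson norms are proportional. After a unitary identification of the two quotients, their operators $S_{z_j}$ differ in degree $k$ by the factor $((k+n+1)/(k+1))^{1/2}=1+O(1/k)$. The degree $k$ part of the quotient has dimension $O(k^{d-1})$, so the difference lies in $\cC_p$ for $p>d$. Thus corollary 5.3 contains the homogeneous conjecture in the Drury--Arveson space, and gives a proof of it independent of [DFT26]. We make no claim about nongraded submodules of that space.

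\end{document}
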